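\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Trace}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Eigenvalue universality for matrix random walks]{Eigenvalue universality for matrix random walks and the free multiplicative Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X_1,\dots,X_k$ be independent $N\times N$ matrices with i.i.d.\ real or complex entries of mean zero and variance one, and let $B$ be the product of the matrices $I+\sqrt{t/(kN)}\,X_j$. We prove that when $N$ and $k$ tend to infinity, at any relative speed, the empirical eigenvalue distribution of $B$ converges to the Brown measure of the free multiplicative Brownian motion $b_t$, and the spectrum of $B$ converges to the closure of Biane's domain $\Sigma_t$. No density, invariance, or higher moment is assumed. The same conclusions follow for Brownian motion on $\mathrm{GL}(N;\mathbb{R})$.

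We also show that, outside $\overline{\Sigma}_t$, the normalized characteristic polynomial converges to the exponential of an explicit Gaussian analytic function. This result, and the absence of outliers, need only Lindeberg's condition.

Inside the domain, the main tool is a one-sided inequality for regularized determinants, which survives being iterated over an arbitrary number of steps.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \emph{circular law} says that the eigenvalues of a large matrix with i.i.d.\ entries of mean zero and variance $1/N$ fill out the unit disk uniformly. Ginibre \cite{Gin} found it for Gaussian entries. Its final form consists of two theorems, neither of which assumes more than the existence of the variance. Tao and Vu \cite{TV2} proved the convergence of the empirical eigenvalue distribution, and Bordenave, Chafa\"\i, and Garc\'\i a-Zelada \cite{BCGZ} proved that there are no outliers.

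The law has a multiplicative counterpart, in which the Ginibre matrix is replaced by the Brownian motion $B_t^N$ on $\mathrm{GL}(N;\C)$. The large-$N$ limit of $B_t^N$ in $\ast$-distribution is the \textbf{free multiplicative Brownian motion} $b_t$ \cite{Biane,Kemp}. Hall and Kemp \cite{HK} showed that the Brown measure $\mu_t$ of $b_t$ is supported in the closure of a domain $\Sigma_t$ introduced by Biane, and predicted that the eigenvalues of $B_t^N$ concentrate there. Driver, Hall, and Kemp \cite{DHK} then computed $\mu_t$. Recently Brailovskaya, Cook, Kemp, and Parraud \cite{BCKP} proved that $\mu_t$ is the limiting eigenvalue distribution of $B_t^N$.

That theorem corresponds to the Gaussian case of the circular law. In this paper, we prove the results that correspond to \cite{TV2} and \cite{BCGZ}. Brownian motion on a group is the scaling limit of random walks, so the natural general model is
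\begin{equation}\label{walk.eq}
B=(I+W_1)(I+W_2)\cdots(I+W_k),\qquad W_j=\sqrt{\frac{t}{kN}}\;X_j,
\end{equation}
where all the entries of the $N\times N$ matrices $X_1,\dots,X_k$ are independent copies of a real or complex random variable $\xi$ with
\begin{equation}\label{moments.eq}
\E\xi=0,\qquad \E|\xi|^2=1.
\end{equation}

\begin{theorem}\label{main.thm}
Fix $t>0$ and a random variable $\xi$ satisfying \eqref{moments.eq}, and let $k=k(N)$ be any sequence tending to infinity. Then the following results hold as $N\to\infty$.
\begin{enumerate}
\item The empirical eigenvalue distribution of $B$ converges weakly in probability to $\mu_t$.
\item The Hausdorff distance between the spectrum of $B$ and $\overline{\Sigma}_t$ converges in probability to zero.
\end{enumerate}
\end{theorem}

The entries may be random signs, for example. They may also have such heavy tails that the operator norms of the steps $W_j$ tend to infinity. Since $k$ may grow as fast as we like, the theorem includes the continuous-time processes.

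\begin{corollary}\label{real.cor}
The conclusions of Theorem \ref{main.thm} hold for the Brownian motion on $\mathrm{GL}(N;\mathbb{R})$ at time $t$, taken with respect to the inner product $N\Tr(X^{\top}Y)$.
\end{corollary}

The absence of outliers comes from a more precise result, in which we let $\xi=\xi_N$ depend on $N$, subject to \textbf{Lindeberg's condition}:
\begin{equation}\label{Lindeberg.eq}
\E\bigl[\,|\xi_N|^2;\ |\xi_N|>\delta\sqrt{kN}\,\bigr]\to0\qquad\text{for all }\delta>0.
\end{equation}
This holds for any fixed $\xi$. It also holds for sparse steps, with each entry equal to a multiple of a random sign with probability $p$ and zero otherwise, as soon as $pkN\to\infty$. Let $\Omega_t$ be the complement of $\overline{\Sigma}_t$ in the Riemann sphere, and put
\begin{equation}\label{Lambda.eq}
\Lambda_t(z,z')=-\log\left(\frac{\exp\Bigl(-\dfrac{t(1-zz')}{(1-z)(1-z')}\Bigr)-zz'}{1-zz'}\right).
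\end{equation}
The logarithm is to be expanded as a power series in $t$. We will see that the series converges for $z,z'\in\Omega_t$, and still does so if $t$ is replaced by $\kappa t$ with $|\kappa|\le1$.

\begin{theorem}\label{outside.thm}
Fix $t>0$, let $k\to\infty$, and assume \eqref{moments.eq} and \eqref{Lindeberg.eq}. Then for each compact subset of $\Omega_t$, the probability that it contains an eigenvalue of $B$ tends to zero. If also $\E\xi_N^2\to\kappa$, then
\[
\frac{\det(B-z)}{(1-z)^N}\longrightarrow\exp\left(\mathcal{G}(z)-\tfrac12\Lambda_{\kappa t}(z,z)\right)
\]
in law, in the topology of locally uniform convergence on $\Omega_t$. Here $\mathcal{G}$ is a centered Gaussian analytic function with
\[
\E\bigl[\mathcal{G}(z)\overline{\mathcal{G}(z')}\bigr]=\Lambda_t(z,\overline{z'}),\qquad \E\bigl[\mathcal{G}(z)\mathcal{G}(z')\bigr]=\Lambda_{\kappa t}(z,z').
\]
\end{theorem}

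With Gaussian steps, the product \eqref{walk.eq} was studied by nonrigorous methods in \cite{GJJN}, and the mean square of the characteristic polynomial was used in \cite{LNW} to locate the domain. The closest rigorous work, besides \cite{BCKP}, is that of Driver, Hall, Ho, Kemp, Nemish, Nikitopoulos, and Parraud \cite{Lima}, who call $\mu_t$ the \emph{lima bean law}. They obtain it for steps that are invariant under left and right multiplication by unitary matrices, letting first $N$ and then $k$ tend to infinity. Eigenvalue convergence for a \emph{fixed} polynomial in independent matrices is treated in \cite{Han1,Han2,CKMYZ}, for entries that are Gaussian or have a bounded density. For the complex Brownian motion itself, strong convergence is proved in \cite{BCC} and Gaussian fluctuations of traces of polynomials in \cite{CK}.

The difficulty in the first part of Theorem \ref{main.thm} is, as usual, that $B-z$ might have too many small singular values. In the additive problem one controls them by the randomness of a single row. Here a row of one factor carries only a small fraction of the noise, the factors are far from Gaussian, and with two moments there is no rate of convergence to exploit. We use instead an inequality that goes in only one direction. Let $\tr$ be the normalized trace, let $\|M\|_2^2=\tr(MM^*)$, and define the \textbf{regularized log-determinant}
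\begin{equation}\label{L.eq}
L(M,z,\eta)=\tr\log\bigl((M-z)(M-z)^*+\eta^2\bigr).
\end{equation}

\begin{theorem}\label{step.thm}
Let $X$ be an $N\times N$ matrix of independent copies of $\xi$, where $\xi$ satisfies \eqref{moments.eq}, and let $z\ne0$. There are constants $c,C>0$, depending only on $|z|$ and the law of $\xi$, such that
\[
\E\,L\bigl(M(I+\eps N^{-1/2}X),z,\eta\bigr)\ \ge\ L(M,z,\eta+c\eps^2)-C\eps^2\bigl(1+\|M\|_2^2\bigr)
\]
for all $N\ge2$, $0<\eps\le1/4$, $\eta\ge N^{-1/3}$, and every deterministic matrix $M$.
\end{theorem}

Thus each step removes an amount of regularization proportional to its variance, at a proportional cost. The step may be much larger or much smaller than $\eta$. The idea that noise regularizes the Brown measure goes back to \'Sniady \cite{Sniady}, and the It\^o computation behind the inequality is a finite-$N$ relative of the differential equation in \cite{DHK}. Our proof of Theorem \ref{outside.thm} builds on the characteristic polynomial method of \cite{BCGZ}; see also \cite{Coste} for its use with sparse matrices. We estimate second moments only for the Taylor coefficients of low order, and control the others by the support theorem of Hall and Kemp.

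Section \ref{outline.sec} reduces Theorem \ref{main.thm} to Theorem \ref{outside.thm} and three propositions. These results, and Theorem \ref{step.thm}, are proved in Section \ref{proofs.sec}.

\section{Preliminaries}

\subsection{Random walks and their large-$N$ limit}

Throughout, $\eps^2=t/k$ and $B_n=(I+W_1)\cdots(I+W_n)$, so that $B=B_k$. We write $\sigma_{\min}$ for the smallest singular value, and $C$ for constants that may change from line to line. Since $\E[W_jW_j^*]=\eps^2I$, we have
\begin{equation}\label{L2bound.eq}
\E\|B_n\|_2^2=(1+\eps^2)^n\le e^t.
\end{equation}

Under \eqref{Lindeberg.eq}, we may choose $\delta_N\to0$ so that, for an entry $x$ of $W_j$, the truncated entry
$x'=x\mathbf{1}_{\{|x|\le\delta_N\}}-\E[x\mathbf{1}_{\{|x|\le\delta_N\}}]$ satisfies
\begin{equation}\label{trunc.eq}
\E x'=0,\qquad |x'|\le2\delta_N,\qquad \E|x-x'|^2=o\bigl(1/(kN)\bigr).
\end{equation}

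Let $c_t$ be a free circular Brownian motion in a tracial von Neumann algebra $(\mathcal{A},\tau)$. The process $b_t$ is the solution of $db_t=b_t\,dc_t$ with $b_0=1$. We use the notation \eqref{L.eq} in $\mathcal{A}$ as well, with $\tau$ in place of $\tr$. In either setting, $L$ is increasing in $\eta$. Since $Y^*(YY^*+\eta^2)^{-1}$ has norm at most $1/(2\eta)$, differentiating along a line segment gives
\begin{equation}\label{Lip.eq}
|L(M,z,\eta)-L(M',z,\eta)|\le\eta^{-1}\|M-M'\|_2.
\end{equation}

\subsection{The domains $\Sigma_t$}

Define
\[
T(z)=|z-1|^2\,\frac{\log(|z|^2)}{|z|^2-1},
\]
extended by continuity to the unit circle and by $T(0)=T(\infty)=\infty$. According to \cite{DHK}, we have $\Sigma_t=\{T<t\}$ and $\Omega_t=\{T>t\}$, and each component of $\Omega_t$ contains $0$ or $\infty$. We will use the following way of writing $T$:
\begin{equation}\label{logmean.eq}
\frac{t}{T(z)}=\int_0^1\alpha^{1-s}\beta^s\,ds,\qquad \alpha=\frac{t}{|1-z|^2},\quad\beta=\frac{t|z|^2}{|1-z|^2}.
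\end{equation}

\subsection{Brown measure}

The Brown measure \cite{Brown} of $b_t$ is the probability measure $\mu_t$ determined by
\[
U_t(z):=\lim_{\eta\downarrow0}L(b_t,z,\eta)=\int\log(|z-\lambda|^2)\,d\mu_t(\lambda).
\]

\begin{theorem}[Hall--Kemp \cite{HK}; Driver--Hall--Kemp \cite{DHK}]\label{Brown.thm}
The measure $\mu_t$ is absolutely continuous, is supported in $\overline{\Sigma}_t$, and is invariant under $\lambda\mapsto1/\lambda$. Its density is strictly positive on $\Sigma_t$, and is given there by an explicit formula that is continuous in $(t,\lambda)$.
\end{theorem}

We need two consequences. First,
\begin{equation}\label{Uoutside.eq}
U_t(z)=\log(|1-z|^2)\qquad\text{if }T(z)>t.
\end{equation}
Indeed, $\int\lambda^n\,d\mu_t=\tau(b_t^n)=1$ for all integers $n$ (see \cite{HK}), and $U_t(0)=0$ by the invariance. Thus \eqref{Uoutside.eq} holds near $0$ and near $\infty$, and both sides are harmonic off $\overline{\Sigma}_t$. Second, by Scheff\'e's lemma, $\mu_t$ is continuous in $t$ in total variation, so that
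\begin{equation}\label{Ucont.eq}
U_s\to U_t\quad\text{in }L^1_{\mathrm{loc}}(\C)\text{ as }s\to t.
\end{equation}

\subsection{Two anticoncentration estimates}

Let $\xi$ be fixed and satisfy \eqref{moments.eq}.

\begin{theorem}[Tao--Vu {\cite[Theorem 2.1]{TV1}}]\label{TV.thm}
For each $A_1$ there are $A_2$ and $C$ such that, if $X$ is an $N\times N$ matrix of independent copies of $\xi$ and $M$ is deterministic with $\|M\|\le N^{A_1}$, then $\Prob(\sigma_{\min}(M+X)\le N^{-A_2})\le C/N$.
\end{theorem}

If $S_q$ is a sum of $q$ independent copies of $\xi$, then the Kolmogorov--Rogozin inequality \cite[Chapter III]{Petrov}, applied to the real or the imaginary part, gives
\begin{equation}\label{KR.eq}
\sup_{w\in\C}\Prob(|S_q-w|\le r)\le C(1+r)/\sqrt{q},\qquad r>0.
\end{equation}

\section{The characteristic polynomial and the domain $\Sigma_t$}\label{charpoly.sec}

In this section, we express the characteristic polynomial of $B$ as the determinant of a matrix that is linear in the noise. The domain $\Sigma_t$ then appears as the set where the variance profile of that matrix has spectral radius greater than one.

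\subsection{As a sum over cycles}

For $z\ne1$ in the Riemann sphere, let $g(z)$ be the $k\times k$ matrix
\[
g_{ij}(z)=\frac{1}{1-z}\quad(i\ge j),\qquad g_{ij}(z)=\frac{z}{1-z}\quad(i<j).
\]
Let $\mathbf{W}$ be block diagonal with blocks $W_1,\dots,W_k$, and set
\[
A(z)=\mathbf{W}\,(g(z)\otimes I_N),\qquad F_N(z,w)=\det(I+wA(z))=\sum_{r\ge0}F_{N,r}(z)w^r.
\]

\begin{lemma}\label{linearize.lem}
If $B^w=(I+wW_1)\cdots(I+wW_k)$, then $F_N(z,w)=\det(B^w-z)/(1-z)^N$.
\end{lemma}

\begin{proof}
We may assume $w=1$ and $z\ne0,\infty$. Let $P$ be the $k\times k$ matrix whose nonzero entries are $P_{j,j+1}=1$ and $P_{k,1}=1/z$. Block elimination gives
\[
\det\bigl(I-(I+\mathbf{W})(P\otimes I_N)\bigr)=\det(I-B/z).
\]
Divide this identity by its special case $\mathbf{W}=0$. Since $P^k=I/z$, we have $-P(I-P)^{-1}=-(P+\cdots+P^k)/(1-1/z)=g(z)$, and the claim follows.
\end{proof}

An \textbf{edge} is a triple $e=(j,a,b)$, viewed as an arrow with label $j\in\{1,\dots,k\}$ from the vertex $a$ to the vertex $b$ in $\{1,\dots,N\}$. Write $x_e=(W_j)_{ab}$, and for $e'=(j',a',b')$ put $H_{ee'}=g_{jj'}(z)\mathbf{1}_{\{b=a'\}}$. Writing $\mathbf{W}$ as a sum of rank-one matrices, one for each edge, we find that $F_N(z,w)=\det(I+w\operatorname{diag}(x_e)H)$. Therefore
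\begin{align}
F_{N,r}(z)&=\sum_{|S|=r}\det(H_S)\prod_{e\in S}x_e,\label{Fr.eq}\\
p_{N,r}(z)&:=\Tr(A(z)^r)=\sum_{e_1,\dots,e_r}\ \prod_{l=1}^r x_{e_l}H_{e_le_{l+1}},\label{pr.eq}
\end{align}
where $H_S$ is the principal submatrix on the set $S$ of edges, and $e_{r+1}=e_1$. For small $w$, we have
\begin{equation}\label{Newton.eq}
\log F_N(z,w)=\sum_{r\ge1}(-1)^{r-1}p_{N,r}(z)\,w^r/r.
\end{equation}

\subsection{The variance kernel}

Define a $k\times k$ matrix $K(z,z')$ by
\[
K(z,z')_{ij}=\eps^2g_{ij}(z)g_{ij}(z').
\]
Note that $K(z,\bar z)_{ij}=\eps^2|g_{ij}(z)|^2$. A disk centered at $\infty$ will mean a disk in the coordinate $1/z$.

\begin{lemma}\label{kernel.lem}
Each $z_0\in\Omega_t$ is the center of a closed disk $D\subset\Omega_t$ with the following property. There are $\rho<1$ and $C_0\in\mathbb{N}$ such that, for all large $k$, all $z\in D$, and all $r\ge1$,
\[
t/T(z)\le\rho,\qquad\Tr\bigl(K(z,\bar z)^r\bigr)\le C_0\rho^r.
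\]
Furthermore, the limits $\theta_r(z,z')=\lim_{k\to\infty}\Tr(K(z,z')^r)$ exist, and
\begin{equation}\label{theta.eq}
\sum_{r\ge1}\kappa^r\theta_r(z,z')/r=\Lambda_{\kappa t}(z,z'),\qquad z,z'\in\Omega_t,\quad|\kappa|\le1.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{logmean.eq}, we can choose $\alpha,\beta$ slightly larger than their values at $z_0$, and $\rho$ with $\int_0^1\alpha^{1-s}\beta^s\,ds<\rho<1$. For $z$ near $z_0$, the entries of $K(z,\bar z)$ are bounded by those of the matrix $K_0$ equal to $\alpha/k$ for $i\ge j$ and to $\beta/k$ for $i<j$. This matrix has the positive eigenvector $v_j=(\alpha/\beta)^{j/k}$, with eigenvalue
\[
\frac1k\sum_{l=0}^{k-1}\alpha^{1-l/k}\beta^{l/k},
\]
which is less than $\rho$ for large $k$. The entries of $v$ are bounded above and below uniformly in $k$, so the row sums of $K_0^{r-1}$ are at most $C\rho^{r-1}$. Since the entries of $K_0$ are at most $C/k$, the trace bound follows.

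The traces $\Tr(K(z,z')^r)$ are Riemann sums, so they converge. By Cauchy--Schwarz, they are bounded by the geometric mean of $\Tr(K(z,\bar z)^r)$ and $\Tr(K(z',\overline{z'})^r)$, and so they decay exponentially in $r$. Thus the left-hand side of \eqref{theta.eq} is the limit of $-\log\det(I-\kappa K(z,z'))$. The matrix $\kappa K(z,z')$ equals $a=\kappa\eps^2/((1-z)(1-z'))$ on and below the diagonal and $b=azz'$ above it. An elementary calculation gives
\[
\det(I-\kappa K(z,z'))=\frac{a(1-a+b)^k-b}{a-b},
\]
and letting $k\to\infty$ we obtain \eqref{Lambda.eq}, with $\kappa t$ in place of $t$.
\end{proof}

\begin{remark}
Biane defined $\Sigma_t$ through the function $f_t(z)=z\exp(\frac t2\frac{1+z}{1-z})$, its boundary being the closure of the set where $|f_t(z)|=1$ and $|z|\ne1$. The argument of the logarithm in \eqref{Lambda.eq} is a nonvanishing exponential times
\[
\frac{1-f_t(z)f_t(z')}{1-zz'}.
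\]
Thus $f_t$ can be read off from the fluctuations of the characteristic polynomial, and $\partial\Sigma_t$ is where their variance becomes infinite.
\end{remark}

\begin{lemma}\label{second.lem}
With the notation of Lemma \ref{kernel.lem}, for large $k$ and all $z\in D$ and $r\ge1$,
\[
\E|F_{N,r}(z)|^2\le(r+1)^{C_0}\rho^r\,e^{r^2/(2N)}.
\]
\end{lemma}

\begin{proof}
The monomials in \eqref{Fr.eq} are orthogonal. Hence
\[
\E|F_{N,r}(z)|^2=\frac{1}{r!}\Bigl(\frac{\eps^2}{N}\Bigr)^r\sum_{e_1,\dots,e_r}\bigl|\det(H_{e_le_{l'}})_{l,l'=1}^r\bigr|^2.
\]
Write $e_l=(j_l,a_l,b_l)$ and $m_v=\#\{l:a_l=v\}$. A permutation $\pi$ contributes to the determinant only if $b_l=a_{\pi(l)}$ for all $l$, and there are at most $\prod_vm_v!$ such permutations. By Cauchy--Schwarz, the squared determinant is at most
\[
\prod_vm_v!\ \sum_\pi\prod_{l=1}^r|g_{j_lj_{\pi(l)}}|^2\,\mathbf{1}_{\{b_l=a_{\pi(l)}\}}.
\]
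For fixed $\pi$, the $b_l$ are determined by the $a_l$. The sum of $\prod_vm_v!$ over the $a_l$ is $N(N+1)\cdots(N+r-1)\le N^re^{r^2/(2N)}$. The sum over the $j_l$, including the factor $\eps^{2r}$, is a product of traces of powers of $K(z,\bar z)$, one for each cycle of $\pi$. Finally,
\[
\frac1{r!}\sum_\pi C_0^{\#\mathrm{cycles}(\pi)}=\binom{r+C_0-1}{r}\le(r+1)^{C_0}.\qedhere
\]
\end{proof}

\section{An outline of the proof of Theorem \ref{main.thm}}\label{outline.sec}

The empirical eigenvalue distribution of $B$ is $1/(4\pi)$ times the Laplacian of $L(B,z,0)$. We pass from a fixed value of $\eta$ to $\eta=0$ in three stages.

\begin{proposition}\label{macro.prop}
Assume \eqref{moments.eq} and \eqref{Lindeberg.eq}, and let $n\le k$ satisfy $nt/k\to s>0$. Then for all $z\in\C$ and $\eta>0$, we have $L(B_n,z,\eta)\to L(b_s,z,\eta)$ in $L^1(\Prob)$.
\end{proposition}

The next result comes from applying Theorem \ref{step.thm} to the last few steps of the walk. Their total variance is small, but it suffices to bring $\eta$ from a constant down to a negative power of $N$.

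\begin{proposition}\label{meso.prop}
Under the assumptions of Theorem \ref{main.thm}, for almost every $z$, we have $L(B,z,N^{-1/3})\to U_t(z)$ in $L^1(\Prob)$. Moreover, the proportion $\nu_N(z)$ of singular values of $B-z$ below $N^{-1/4}$ satisfies $\E\nu_N(z)=o(1/\log N)$.
\end{proposition}

\begin{proposition}\label{micro.prop}
Under the assumptions of Theorem \ref{main.thm}, there is a constant $A$ such that $\Prob(\sigma_{\min}(B-z)\ge N^{-A})\to1$ for every $z\in\C$.
\end{proposition}

These results, together with Theorem \ref{outside.thm}, give our main theorem.

\begin{proof}[Proof of Theorem \ref{main.thm}]
On the event in Proposition \ref{micro.prop}, we separate the singular values above and below $N^{-1/4}$ to get
\[
0\le L(B,z,N^{-1/3})-L(B,z,0)\le N^{-1/6}+C\nu_N(z)\log N.
\]
Thus $L(B,z,0)\to U_t(z)$ in probability for almost every $z$. Let $\lambda_1,\dots,\lambda_N$ be the eigenvalues of $B$. The integral of $L(B,z,0)^2$ over a bounded set is at most $C(1+N^{-1}\sum|\lambda_i|^2)\le C(1+\|B\|_2^2)$, which has bounded expectation by \eqref{L2bound.eq}. Hence $L(B,\cdot,0)\to U_t$ in $L^1_{\mathrm{loc}}(\C)$, in probability. Taking Laplacians proves Point (1).

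Since $\mu_t$ gives positive mass to every disk centered in $\overline{\Sigma}_t$, Point (1) shows that, with probability tending to one, every point of $\overline{\Sigma}_t$ is close to an eigenvalue. By Theorem \ref{outside.thm}, every eigenvalue is close to $\overline{\Sigma}_t$. This proves Point (2).
\end{proof}

\begin{proof}[Proof of Corollary \ref{real.cor}]
Let $C_t$ be a matrix of independent real Brownian motions of variance $t/N$. Up to the scalar factor $e^{t/(2N)}$, the Brownian motion on $\mathrm{GL}(N;\mathbb{R})$ is the solution of the It\^o equation $dB_t=B_t\,dC_t$. For real Gaussian $\xi$, the product \eqref{walk.eq} is the Euler approximation to this equation, which converges in probability as $k\to\infty$ with $N$ fixed. Choose $k(N)\ge N$ so large that, with probability at least $1-1/N$, the two sets of eigenvalues can be matched to within $1/N$. Then apply Theorem \ref{main.thm}.
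\end{proof}

\section{Proofs}\label{proofs.sec}

We prove Proposition \ref{macro.prop} first, then Theorem \ref{outside.thm}, then Theorem \ref{step.thm} and Proposition \ref{meso.prop}, and finally Proposition \ref{micro.prop}.

\subsection{The regularized determinant}

\begin{proof}[Proof of Proposition \ref{macro.prop}]
Fix $q$, divide $\{1,\dots,n\}$ into $q$ consecutive blocks of sizes $n_i=n/q+O(1)$, and let $V_i$ be the sum of the $W_j$ in the $i$th block. The matrix $B_n$ is the sum, over all subsets $J$ of $\{1,\dots,n\}$, of the ordered products $W_J=\prod_{j\in J}W_j$. These products are orthogonal for the inner product $\E\tr(MM'^*)$, and $\E\|W_J\|_2^2=\eps^{2|J|}$. The terms in which $J$ meets each block at most once add up to $\prod_i(I+V_i)$. Therefore
\[
\E\Bigl\|B_n-\prod_{i=1}^q(I+V_i)\Bigr\|_2^2=(1+\eps^2)^n-\prod_{i=1}^q(1+n_i\eps^2)\longrightarrow e^s-(1+s/q)^q.
\]
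Likewise, if $v_i=c_{is/q}-c_{(i-1)s/q}$, the free It\^o isometry gives
\[
\Bigl\|b_s-\prod_{i=1}^q(1+v_i)\Bigr\|_2^2=e^s-(1+s/q)^q.
\]
This quantity tends to zero as $q\to\infty$. By \eqref{Lip.eq}, it suffices to prove convergence of $L$ for the products of $q$ factors.

By \eqref{trunc.eq} and a telescoping sum, truncating the entries of the $W_j$ changes $\prod_i(I+V_i)$ by $o(1)$ in mean square. After truncation, an entry $v$ of $V_i$ is centered and satisfies $N\E|v|^2\to s/q$. Rosenthal's inequality gives
\[
\E|v|^p\le C_p\bigl(N^{-p/2}+\delta_N^{p-2}N^{-1}\bigr)=o(1/N),\qquad p\ge3.
\]
The usual moment calculation now applies to the normalized trace of a word in the $V_i$ and $V_i^*$. A closed walk that uses $E$ distinct entries, each at least twice, visits at most $E+1$ vertices. So only trees traversed once in each direction contribute to the limiting expectation, and these give the moments of the free circular family $v_1,\dots,v_q$. The same count, for two walks sharing an entry, shows that the variance is $O(1/N)$.

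Thus all moments of the squared singular values of $\prod_i(I+V_i)-z$ converge in probability to those of the bounded operator $\prod_i(1+v_i)-z$. It follows that $L$ converges in probability. It is bounded in $L^2(\Prob)$ by \eqref{Lip.eq}, so it also converges in $L^1(\Prob)$.
\end{proof}

\subsection{Outside the domain}

In this subsection, we assume \eqref{moments.eq} and \eqref{Lindeberg.eq}. Given $z_0\in\Omega_t$, let $D$ and $\rho$ be as in Lemma \ref{kernel.lem}, let $D'$ be the concentric disk of half the radius, and choose $R>1$ with $R^6\rho<1$.

\begin{lemma}\label{tight.lem}
The supremum of $|F_N(z,w)|$ over $z\in D'$ and $|w|\le R$ is bounded in probability.
\end{lemma}

\begin{proof}
Choose $\delta>0$ with $e^{\delta/2}\le R^2$. Lemma \ref{second.lem} and the mean value inequality give, for $r\le\delta N$,
\[
R^r\,\E\sup_{D'}|F_{N,r}|\le C(r+1)^{C_0}(R^4\rho)^{r/2},
\]
which is summable in $r$. It remains to treat $r>\delta N$.

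Let $u_N(z,w)=\max\bigl(0,N^{-1}\log|F_N(z,w)|^2\bigr)$. Fix a finite $z\in D$ and $0<|w|\le R^3$. The matrix $B^w$ is again of the form \eqref{walk.eq}, with time parameter $|w|^2t<T(z)$. By Lemma \ref{linearize.lem} and Proposition \ref{macro.prop},
\[
\limsup_{N\to\infty}\E\,u_N(z,w)\le L(b_{|w|^2t},z,\eta)-\log(|1-z|^2)
\]
for every $\eta>0$. By \eqref{Uoutside.eq}, the right-hand side decreases to zero as $\eta\downarrow0$. Meanwhile, the arithmetic--geometric mean inequality gives
\[
\E\,u_N(z,w)\le\frac{\E\|B^w-z\|_2^2}{|1-z|^2}\le1+\frac{e^{|w|^2t}}{|1-z|^2},
\]
which is bounded on $D\times\{|w|\le R^3\}$. Hence the integral of $u_N$ over this set tends to zero in expectation.

Since $u_N$ is nonnegative and plurisubharmonic, its supremum over $D'\times\{|w|\le R^2\}$ tends to zero in probability. By Cauchy's estimates, $\sup_{D'}|F_{N,r}|\le R^{-2r}e^{o(N)}$ for all $r$ simultaneously, with the $o(N)$ understood in probability. Thus $\sum_{r>\delta N}R^r\sup_{D'}|F_{N,r}|\to0$ in probability.
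\end{proof}

\begin{lemma}\label{traces.lem}
Suppose $\E\xi_N^2\to\kappa$. Then the variables $p_{N,r}(z)$, for $r\ge1$ and $z\in\Omega_t$, converge in finite-dimensional distributions to a Gaussian family $p_r(z)$. The limits are independent for different $r$, and satisfy
\begin{gather*}
\E p_{2l}(z)=\kappa^l\theta_l(z,z),\qquad\E p_{2l-1}(z)=0,\\
\E\bigl[p_r^\circ(z)\overline{p_r^\circ(z')}\bigr]=r\,\theta_r(z,\overline{z'}),\qquad
\E\bigl[p_r^\circ(z)p_r^\circ(z')\bigr]=r\kappa^r\theta_r(z,z'),
\end{gather*}
where $p_r^\circ=p_r-\E p_r$.
\end{lemma}

\begin{proof}
We first reduce to truncated entries. For a set $S$ of $r$ edges, \eqref{trunc.eq} gives
\[
\E\Bigl|\prod_{e\in S}x_e-\prod_{e\in S}x_e'\Bigr|^2=o\bigl((\eps^2/N)^r\bigr),
\]
and these differences are orthogonal for different $S$. By \eqref{Fr.eq} and Lemma \ref{second.lem}, truncation changes $F_{N,r}(z)$ by $o(1)$ in $L^2(\Prob)$. By \eqref{Newton.eq}, $p_{N,r}$ is a fixed polynomial in $F_{N,1},\dots,F_{N,r}$, which are bounded in $L^2(\Prob)$. So truncation changes $p_{N,r}(z)$ by $o(1)$ in probability.

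Assume, then, that the entries are truncated, and consider the expectation of a product of finitely many $p_{N,r}(z)$ and their conjugates. By \eqref{pr.eq}, it is a sum over families of closed walks, of total length $m$, say, in which each edge that occurs is used at least twice. Group the families by the pattern of coincidences among their edges and among their vertices. A pattern with $E$ distinct edges and $V$ distinct vertices has at most $k^EN^V$ realizations, each contributing $O((kN)^{-E}\delta_N^{m-2E})$. Each vertex has an outgoing edge, so $V\le E$. The pattern is therefore negligible unless $V=E$ and $m=2E$.

If $V=E$, the edges form disjoint simple cycles, and each walk winds around one of them. If also $m=2E$, each cycle is covered either twice by one walk or once by each of two walks. The sum over the vertices gives $N^E(1+o(1))$, and the sum over the labels factors over the cycles. In the limit, a walk going twice around a cycle of length $l$ gives $\kappa^l\theta_l(z,z)$, or its conjugate. Two walks sharing a cycle of length $r$ can be aligned in $r$ ways. They give $r\theta_r(z,\overline{z'})$ if just the second is conjugated, and $r\kappa^r\theta_r(z,z')$, or its conjugate, if neither or both are. This is Wick's formula for the moments of the stated Gaussian family.
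\end{proof}

\begin{proof}[Proof of Theorem \ref{outside.thm}]
For the statement about outliers we may pass to a subsequence, so we assume throughout that $\E\xi_N^2\to\kappa$. Cover $\Omega_t$ by the interiors of countably many disks $D'$ as above. By Lemma \ref{tight.lem} and Montel's theorem, the functions $F_N$ are jointly tight in the spaces of holomorphic functions on the corresponding open polydisks $\operatorname{int}D'\times\{|w|<R\}$.

Let $F$ be a subsequential limit. Then $F(z,0)=1$. By \eqref{Newton.eq} and Lemma \ref{traces.lem}, the Taylor coefficients of $\log F(z,w)$ at $w=0$ are $(-1)^{r-1}p_r(z)/r$, where the $p_r$ are holomorphic and have the joint law described in that lemma. Lemma \ref{kernel.lem} gives $\E|p_r(z)|^2\le Cr\rho^r$ on $D'$. Since $R^2\rho<1$, the mean value inequality shows that the Taylor series of $\log F$ almost surely converges locally uniformly on the whole polydisk. By the identity theorem,
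\[
F(z,1)=\exp\Bigl(\sum_{r\ge1}(-1)^{r-1}p_r(z)/r\Bigr),\qquad z\in\Omega_t.
\]
By \eqref{theta.eq}, the exponent has mean $-\frac12\Lambda_{\kappa t}(z,z)$ and the covariances stated in the theorem. This identifies the law of every subsequential limit, and proves the convergence.

The limit has no zeros. So the minimum of $|F_N(\cdot,1)|$ over a compact subset of $\Omega_t$ converges in law to a strictly positive random variable. By Lemma \ref{linearize.lem}, the eigenvalues of $B$ in $\Omega_t$ are the zeros of $F_N(\cdot,1)$, and the statement about outliers follows.
\end{proof}

\subsection{A general lower bound on the determinant}

From now on, $\xi$ is fixed. In the proof of Theorem \ref{step.thm}, the number $\eps\le1/4$ is arbitrary and $W=\eps N^{-1/2}X$. Let $G_s$ be a matrix of independent standard complex Brownian motions, scaled so that each entry has variance $s/N$. We first prove the inequality for a Gaussian step. We then show that a general step does at least as well as a Gaussian step of smaller variance.

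\begin{lemma}\label{Gauss.lem}
For $z\ne0$, $0<\sigma\le1/16$, $\eta\ge N^{-1/3}$, and any matrix $M$, we have
\[
\E\,L(M(I+G_\sigma),z,\eta)\ge L(M,z,\eta+\sigma)-C\sigma,
\]
where $C$ depends only on $|z|$.
\end{lemma}

\begin{proof}
For $0\le s\le\sigma$, put
\[
Y=M(I+G_s)-z,\quad\eta_s=\eta+\sigma-s,\quad Q=(YY^*+\eta_s^2)^{-1},\quad m=\eta_s\tr Q.
\]
By It\^o's formula, $L(M(I+G_s),z,\eta_s)$ is the sum of a martingale with bounded integrand and a term with drift
\begin{equation}\label{drift.eq}
\tr(M^*QM)\bigl(1-\tr(Y^*QY)\bigr)-2m=\tr(QMM^*)\,\eta_s^2\tr Q-2m.
\end{equation}
If $\|G_s\|\le1$, then
\[
4MM^*\ge(Y+z)(Y+z)^*\ge\tfrac12|z|^2-YY^*,
\]
so that $\tr(QMM^*)\ge\frac18|z|^2\tr Q-\frac14$. Since $\eta_s^2\tr Q\le1$, the drift is then at least
\[
\tfrac18|z|^2m^2-2m-\tfrac14\ \ge\ -8|z|^{-2}-\tfrac14.
\]
In any case the drift is at least $-2/\eta\ge-2N^{1/3}$. For $s\le1/16$, the probability that $\|G_s\|>1$ is exponentially small in $N$. The expected drift is therefore at least $-C$.
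\end{proof}

The point of this computation is that the gain from the noise is quadratic in $m$, while the cost of lowering $\eta$ is linear. No information about the size of $m$ is needed.

The next lemma is a variant of the estimate in \cite{TV2} for the distance from a random vector to a subspace.

\begin{lemma}\label{form.lem}
There are $c_1\in(0,1]$ and $C$, depending only on the law of $\xi$, with the following property. If $\zeta\in\C^N$ has independent entries distributed as $\bar\xi$, and $0\le\Gamma\le I$ has $\gamma=\tr\Gamma>0$, then
\[
\Prob(\zeta^*\Gamma\zeta<c_1N\gamma)\le C/(N\gamma).
\]
\end{lemma}

\begin{proof}
Choose $r$ so that $\Prob(|\xi|\le r)\ge1/2$ and the conditional variance $\sigma^2$ of $\xi$ given $|\xi|\le r$ is positive. Note that $\sigma^2\le2$. Condition on the set $J=\{b:|\zeta_b|\le r\}$ and on the entries outside $J$. Then $\zeta=\mu+\zeta'$, where $\mu$ is deterministic and $\zeta'$ is supported on $J$, with independent centered entries of variance $\sigma^2$ bounded by $2r$.

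The conditional mean of $\zeta^*\Gamma\zeta$ is $E_0=\mu^*\Gamma\mu+\sigma^2\sum_{b\in J}\Gamma_{bb}$. Since $\Gamma^2\le\Gamma$, its conditional variance is at most
\[
C\Bigl(|\Gamma\mu|^2+\sum_{b,b'\in J}|\Gamma_{bb'}|^2\Bigr)\le CE_0.
\]
So $\zeta^*\Gamma\zeta\ge E_0/2$ with conditional probability at least $1-C/E_0$. Finally, $\sum_{b\in J}\Gamma_{bb}$ has mean at least $N\gamma/2$ and variance at most $N\gamma$. It is therefore at least $N\gamma/4$ with probability at least $1-16/(N\gamma)$. We may take $c_1=\sigma^2/8$.
\end{proof}

\begin{lemma}\label{replace.lem}
Let $c=4c_1/9$. For $N\ge2$, $\eta>0$, and all $M$ and $z$, we have
\[
\E\,L(M(I+W),z,\eta)\ge\E\,L(M(I+G_{c\eps^2}),z,\eta)-C\eps^2\|M\|_2^2\,\frac{\log N}{N\eta^2}.
\]
\end{lemma}

\begin{proof}
We replace the rows of $W$ by those of $G_{c\eps^2}$, one at a time. Fix a row index $a$ and condition on the other rows of the current matrix. Let $W^0$ be that matrix with its $a$th row set to zero, and put $Y=M(I+W^0)-z$. Inserting the row $x^{\top}$ changes $Y$ to $Y+ux^{\top}$, where $u$ is the $a$th column of $M$. Define
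\[
Q=(YY^*+\eta^2)^{-1},\quad y=Y^*Qu,\quad\beta=u^*Qu,\quad\Gamma=I-Y^*QY,\quad d=|u|^2/\eta^2.
\]
Then $0<\Gamma\le I$ and $|y|^2\le\beta\le d$. The determinant formula for a perturbation of rank two gives
\begin{equation}\label{ratio.eq}
\Phi(x):=\frac{\det\bigl((Y+ux^{\top})(Y+ux^{\top})^*+\eta^2\bigr)}{\det(YY^*+\eta^2)}=|1+x^{\top}y|^2+\beta\,x^{\top}\Gamma\bar x.
\end{equation}
In particular, $\Phi(x)\le2+3d|x|^2$. Exchanging the roles of $Y$ and $Y+ux^{\top}$, we also have
\begin{equation}\label{crude.eq}
1/\Phi(x)\le2+3d|x|^2.
\end{equation}

Put $\gamma=\tr\Gamma$, $\ell=\log(1+c\eps^2\beta\gamma)$, and $\varrho=\eps^2d/N$. If $x$ is the Gaussian row, Jensen's inequality gives
\begin{equation}\label{rowG.eq}
\E\log\Phi(x)\le\log\bigl(1+c\eps^2|y|^2/N+c\eps^2\beta\gamma\bigr)\le\ell+\varrho.
\end{equation}
We claim that, if $x$ is the row of $W$, then
\begin{equation}\label{rowW.eq}
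\E\log\Phi(x)\ge\ell-C\varrho\log N.
\end{equation}

The variable $\omega=x^{\top}y$ is centered and $\E|\omega|^2\le\varrho$. So the event $\mathcal{E}=\{|\omega|\le1/2\}$ satisfies $\Prob(\mathcal{E}^c)\le4\varrho$. By \eqref{crude.eq}, we have $\log\Phi\ge-C\log N-d|x|^2/N$. Since $\E|x|^2=\eps^2$, it follows that
\[
\E[\log\Phi;\mathcal{E}^c]\ge-C\varrho\log N.
\]
On $\mathcal{E}$, we factor $|1+\omega|^2$ out of \eqref{ratio.eq} to get
\[
\log\Phi\ge2\re\omega-2|\omega|^2+\log\bigl(1+\tfrac49\beta\,x^{\top}\Gamma\bar x\bigr).
\]
Since $|\E[\omega;\mathcal{E}]|=|\E[\omega;\mathcal{E}^c]|\le2\varrho$, the first two terms contribute at least $-6\varrho$. The last term is nonnegative, and by Lemma \ref{form.lem} it is at least $\ell$ outside an event of probability $C/(N\gamma)$. Its contribution is therefore at least
\[
\ell-\frac{C\ell}{N\gamma}-\ell\,\min(1,4\varrho).
\]
Now $\ell\le\eps^2d\gamma$, so that $\ell/(N\gamma)\le\varrho$. Also $\ell\le\log(1+N\varrho)$, so that $\ell\min(1,4\varrho)\le C\varrho\log N$. This proves \eqref{rowW.eq}.

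By \eqref{rowG.eq} and \eqref{rowW.eq}, replacing the $a$th row increases $\E L$ by at most $C\varrho\,(\log N)/N$. The sum of $\varrho$ over all $a$ is $\eps^2\|M\|_2^2/\eta^2$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{step.thm}]
Combine Lemma \ref{replace.lem} with Lemma \ref{Gauss.lem}, taking $\sigma=c\eps^2$. The factor $(\log N)/(N\eta^2)$ is bounded for $\eta\ge N^{-1/3}$.
\end{proof}

We now return to the walk, with $\eps^2=t/k$.

\begin{proof}[Proof of Proposition \ref{meso.prop}]
Fix $z\ne0$ and $0<h<t$. Put $n=\lfloor k(1-h/t)\rfloor$ and $\eta_j=N^{-1/3}+c(k-j)\eps^2$. Applying Theorem \ref{step.thm} conditionally on $B_j$, and using \eqref{L2bound.eq}, we find that
\[
\E\,L(B_{j+1},z,\eta_{j+1})\ge\E\,L(B_j,z,\eta_j)-C\eps^2.
\]
Sum over $n\le j<k$. Since $\eta_n\ge ch$, Proposition \ref{macro.prop} gives
\[
\liminf_{N\to\infty}\E\,L(B,z,N^{-1/3})\ge L(b_{t-h},z,ch)-Ch\ge U_{t-h}(z)-Ch.
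\]
By \eqref{Ucont.eq}, there is a sequence $h\to0$ along which $U_{t-h}\to U_t$ almost everywhere. Thus, for almost every $z$, the value $U_t(z)$ is finite and the $\liminf$ is at least $U_t(z)$.

For such $z$ and any fixed $\eta>0$, another application of Proposition \ref{macro.prop} gives
\begin{equation}\label{gap.eq}
\limsup_{N\to\infty}\E\bigl[L(B,z,\eta)-L(B,z,N^{-1/3})\bigr]\le L(b_t,z,\eta)-U_t(z).
\end{equation}
The right-hand side tends to zero as $\eta\downarrow0$. For large $N$, the quantity in brackets is nonnegative, so $L(B,z,N^{-1/3})\to U_t(z)$ in $L^1(\Prob)$. In fact, that quantity is at least $\nu_N(z)\log(\eta^2N^{1/2}/2)$, as we see by keeping only the singular values below $N^{-1/4}$. So \eqref{gap.eq} also shows that $\E\nu_N(z)\log N\to0$.
\end{proof}

\subsection{The smallest singular value}

We will factor most of the walk out of $B-z$ and use the randomness of the remaining steps. For this we need a bound on the inverse of the part that is factored out. It follows from Theorem \ref{outside.thm} at the single point $z=0$.

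\begin{lemma}\label{inverse.lem}
For any sequence $n=n(N)\le k$, we have $\Prob(\|B_n^{-1}\|\le N^2)\to1$.
\end{lemma}

\begin{proof}
Let $\Delta=I+W_j$. Expand $\det\Delta$ as a sum over families of disjoint cycles in the entries of $W_j$. The terms are orthogonal, so
\[
\E|\det\Delta|^2=\sum_r\binom Nr r!\,(\eps^2/N)^r\le(1-\eps^2)^{-1}.
\]
The same bound holds for every principal minor. For $a\ne b$, the entry $\adj(\Delta)_{ab}$ of the adjugate is a sum over simple paths from $a$ to $b$, each multiplied by a sign and by the principal minor on the unused vertices. Its second moment is at most
\[
\sum_{l\ge1}N^{l-1}(\eps^2/N)^l(1-\eps^2)^{-1}=\frac{\eps^2}{N(1-\eps^2)^2}.
\]
Two distinct entries in the same column of $\adj\Delta$ have no monomial in common. Hence $\E[\adj(\Delta)\adj(\Delta)^*]$ is diagonal and at most $(1-\eps^2)^{-2}I$. By independence,
\[
\E\|\adj B_n\|^2\le N(1-\eps^2)^{-2k}\le CN,\qquad\E\prod_{j>n}|\det(I+W_j)|^2\le C.
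\]

By Theorem \ref{outside.thm}, $\det B$ converges in law to a nonvanishing random variable. Thus, with probability tending to one, we have $|\det B_n|\ge1/N$ and $\|\adj B_n\|\le N$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{micro.prop}]
By passing to subsequences, we may treat the cases $k\le N^{12}$ and $k>N^{12}$ separately.

If $k\le N^{12}$, write
\[
B-z=\eps N^{-1/2}B_{k-1}\,(M+X_k),\qquad M=\eps^{-1}N^{1/2}(I-zB_{k-1}^{-1}).
\]
By Lemma \ref{inverse.lem}, with probability tending to one we have $\|B_{k-1}^{-1}\|\le N^2$, and therefore $\|M\|\le N^9$. Since $M$ is independent of $X_k$, the result follows from Theorem \ref{TV.thm}.

If $k>N^{12}$, put $q=\lfloor kN^{-9}\rfloor\ge N^3$ and $n=k-q$, so that $q\eps^2$ is of order $N^{-9}$. Write
\[
(I+W_{n+1})\cdots(I+W_k)=I+V+Z,\qquad V=W_{n+1}+\cdots+W_k.
\]
By orthogonality,
\[
\E\|Z\|^2\le N\bigl((1+\eps^2)^q-1-q\eps^2\bigr)\le CN^{-17}.
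\]
So $\|Z\|\le N^{-8}$ with probability tending to one.

The entries of $V$ are independent copies of $\eps N^{-1/2}S_q$. Let $M$ be any deterministic matrix. Given all the rows of $M+V$ but one, choose a unit vector orthogonal to them. It has a coordinate of modulus at least $N^{-1/2}$. We apply \eqref{KR.eq}, with $r=\sqrt q\,N^{-3/2}$, to the corresponding entry of the remaining row. We find that the distance from this row to the span of the others is at least $\eps r/N$, except with probability $CN^{-3/2}$. The smallest singular value is at least $N^{-1/2}$ times the least of these $N$ distances. Therefore
\[
\Prob\bigl(\sigma_{\min}(M+V)<\eps\sqrt q\,N^{-3}\bigr)\le CN^{-1/2},
\]
and $\eps\sqrt q\,N^{-3}$ is of order $N^{-15/2}$.

We use this bound conditionally on $B_n$, with $M=I-zB_n^{-1}$. Since $B-z=B_n(M+V+Z)$, Lemma \ref{inverse.lem} shows that $\sigma_{\min}(B-z)\ge N^{-10}$ with probability tending to one.
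\end{proof}

\begin{remark}
Point (1) of Theorem \ref{main.thm} is proved here only for a fixed law $\xi$, which is used in Lemma \ref{form.lem} and Proposition \ref{micro.prop}. We do not know whether it holds under Lindeberg's condition alone, as Theorem \ref{outside.thm} does.
\end{remark}

\begin{thebibliography}{99}

\bibitem{BCC} M. Banna, M. Capitaine, and G. C\'ebron, Strong convergence of multiplicative Brownian motions on the general linear group, preprint, 2025.

\bibitem{Biane} P. Biane, Segal--Bargmann transform, functional calculus on matrix spaces and the theory of semi-circular and circular systems, \textit{J. Funct. Anal.} \textbf{144} (1997), 232--286.

\bibitem{BCGZ} C. Bordenave, D. Chafa\"\i, and D. Garc\'\i a-Zelada, Convergence of the spectral radius of a random matrix through its characteristic polynomial, \textit{Probab. Theory Related Fields} \textbf{182} (2022), 1163--1181.

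\bibitem{BCKP} T. Brailovskaya, N. A. Cook, T. Kemp, and F. Parraud, Eigenvalues of Brownian motions on $\mathrm{GL}(N,\C)$, preprint arXiv:2511.10535.

\bibitem{Brown} L. G. Brown, Lidski\u{\i}'s theorem in the type II case. \textit{In} Geometric methods in operator algebras (Kyoto, 1983), 1--35, Longman, 1986.

\bibitem{CK} G. C\'ebron and T. Kemp, Fluctuations of Brownian motions on $\mathrm{GL}_N$, arXiv:1409.5624.

\bibitem{CKMYZ} B. Collins, Y. Kitagawa, A. Miyagawa, W. Yuan, and P. Zhong, Brown measures and spectral convergence for arbitrary GUE polynomials, preprint arXiv:2611.12785.

\bibitem{Coste} S. Coste, Sparse matrices: convergence of the characteristic polynomial seen from infinity, \textit{Electron. J. Probab.} \textbf{28} (2023).

\bibitem{Lima} B. K. Driver, B. C. Hall, C.-W. Ho, T. Kemp, Y. Nemish, E. A. Nikitopoulos, and F. Parraud, Matrix random walks and the lima bean law, preprint, 2025.

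\bibitem{DHK} B. K. Driver, B. C. Hall, and T. Kemp, The Brown measure of the free multiplicative Brownian motion, \textit{Probab. Theory Related Fields} \textbf{184} (2022), 209--273.

\bibitem{Gin} J. Ginibre, Statistical ensembles of complex, quaternion, and real matrices, \textit{J. Math. Phys.} \textbf{6} (1965), 440--449.

\bibitem{GJJN} E. Gudowska-Nowak, R. A. Janik, J. Jurkiewicz, and M. A. Nowak, Infinite products of large random matrices and matrix-valued diffusion, \textit{Nuclear Phys. B} \textbf{670} (2003), 479--507.

\bibitem{HK} B. C. Hall and T. Kemp, Brown measure support and the free multiplicative Brownian motion, \textit{Adv. Math.} \textbf{355} (2019), 106771.

\bibitem{Han1} Y. Han, Brown measure convergence for the spectrum of polynomials in Ginibre matrices, preprint arXiv:2606.01664.

\bibitem{Han2} Y. Han, Universality of Brown measure convergence for non-Gaussian matrix polynomials with adjoints, preprint arXiv:2611.20657.

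\bibitem{Kemp} T. Kemp, The large-$N$ limits of Brownian motions on $\mathrm{GL}_N$, \textit{Int. Math. Res. Not.} (2016), 4012--4057.

\bibitem{LNW} R. Lohmayer, H. Neuberger, and T. Wettig, Possible large-$N$ transitions for complex Wilson loop matrices, \textit{J. High Energy Phys.} 2008, no. 11, 053.

\bibitem{Petrov} V. V. Petrov, Sums of independent random variables. Springer, 1975.

\bibitem{Sniady} P. \'Sniady, Random regularization of Brown spectral measure, \textit{J. Funct. Anal.} \textbf{193} (2002), 291--313.

\bibitem{TV1} T. Tao and V. Vu, Random matrices: the circular law, \textit{Commun. Contemp. Math.} \textbf{10} (2008), 261--307.

\bibitem{TV2} T. Tao and V. Vu, Random matrices: universality of ESDs and the circular law. With an appendix by M. Krishnapur. \textit{Ann. Probab.} \textbf{38} (2010), 2023--2065.

\end{thebibliography}
\end{document}
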